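\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qand}{\quad \textrm{and} \quad}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

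\begin{document}

\title[The strong Breuillard--Green inequality in higher rank]
{The strong Breuillard--Green inequality in compact groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $m(A^2) > 4m(A)(1-m(A))$ for every open set $A$ of Haar measure
$0 < m(A) < 1/2$ in a compact connected group which maps neither onto the
circle nor onto $\SO(3)$, together with a version for two different sets. This
is the strict form of the bound conjectured for $\SO(3)$ by Jing, Tran and
Zhang. It covers sets of all sizes in all compact simple Lie groups of rank at
least two. As a consequence, a compact connected group has a product-free set
of measure $1/4$ if and only if it maps onto the circle or onto $\SO(3)$. The
conjecture for $\SO(3)$ itself is not settled here.
\end{abstract}

\maketitle

\section{The main result}

Throughout, $G$ denotes a compact connected Hausdorff group and $m$ its Haar
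probability measure. For $A, B \subset G$ we write
\[
AB = \{ ab \, : \, a \in A, \ b \in B \} \qand A^2 = AA,
\]
and we call $A$ \textbf{product-free} if $A^2 \cap A = \emptyset$. When a
product set is not measurable, $m(AB)$ stands for its inner measure. The circle
group $\bR/\bZ$ is denoted by $\bT$.

The problem of bounding $m(AB)$ from below goes back to Henstock and Macbeath
\cite{HM}. Kneser \cite{Kn}, for abelian $G$, and Kemperman \cite{Ke}, in
general, proved that $m(AB) \geq \min(1, m(A) + m(B))$ for non-empty compact
sets. Arcs in $\bT$ give equality. Away from the circle, the basic examples
come from the two-dimensional sphere.

\begin{definition}[Angle of a set]
The \textbf{angle} of a Borel set $A \subset G$ is the number
$\theta(A) \in [0,\pi/2]$ determined by $m(A) = \sin^2 \theta(A)$.
\end{definition}

\begin{definition}[Caps]
Fix a unit vector $u \in \bR^3$. For $0 < a < \pi/2$, the \textbf{caps} of
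angle $a$ are the open sets
\[
C^{\pm}_a = \{ g \in \SO(3) \, : \, \angle(gu, \pm u) < 2a \}.
\]
\end{definition}

We have $\theta(C_a^{\pm}) = a$, and $C^+_a C^+_b = C^+_{a+b}$ when
$a + b < \pi/2$. In particular, a cap $A$ of measure less than $1/2$ gives
equality in
\begin{equation}
\label{BG}
m(A^2) \geq 4m(A)(1-m(A)).
\end{equation}
Breuillard and Green asked whether all sufficiently small sets in $\SO(3)$
satisfy $m(A^2) > 3.99\, m(A)$. The \emph{strong Breuillard--Green conjecture}
of Jing, Tran and Zhang \cite[Conjecture 1.3]{JTZ} predicts that \eqref{BG}
holds for every open subset of $\SO(3)$. The known results in this direction
are not specific to $\SO(3)$:

\begin{theorem}[Jing--Tran \cite{JT}, Jing--Tran--Zhang \cite{JTZ}]
\label{known}
Let $G$ be a compact connected semisimple Lie group and let $A \subset G$ be
open, with $0 < m(A) \leq 1/2$.
\begin{itemize}
\item There is an absolute constant $\eta > 0$ such that
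$m(A^2) \geq 2m(A) + \eta\, m(A)(1-2m(A))$.
\item For every $\eps > 0$, we have $m(A^2) > (4-\eps)m(A)$ if $m(A)$ is
sufficiently small.
\end{itemize}
\end{theorem}

\begin{remark}
The proof in \cite{JT} gives $\eta$ of the order $10^{-12}$, whereas \eqref{BG}
is the same inequality with $\eta = 2$. Machado \cite{Ma} determined the
optimal constant which can replace $4$ in the second assertion, for each fixed
group and in the limit $m(A) \to 0$. In groups of large rank, sets which are
not too small can be treated by the quasirandomness method of Gowers \cite{Go}
and by the stronger estimates of Ellis, Kindler, Lifshitz and Minzer
\cite{EKLM}. These results do not give \eqref{BG} for sets of all sizes, for
instance in $\SU(3)$.
\end{remark}

It is thus natural to ask which compact connected groups satisfy \eqref{BG} at
every scale. We answer this question completely for the strict inequality.

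\begin{definition}[Small quotient]
We say that $G$ has a \textbf{small quotient} if there is a continuous
homomorphism from $G$ onto $\bT$ or onto $\SO(3)$.
\end{definition}

A compact connected Lie group has no small quotient exactly when it is
semisimple and all of its simple factors have rank at least two.

\begin{theorem}
\label{main}
Let $G$ be a compact connected group with no small quotient, and let
$A, B, C \subset G$ be Borel sets of positive measure. If
\[
\theta(A) + \theta(B) + \theta(C) \geq \frac{\pi}{2},
\]
then $ABC = G$. Moreover, if $m(A) + m(B) < 1$, then
\begin{equation}
\label{BM}
\sqrt{m(AB)} > \sqrt{m(A)(1-m(B))} + \sqrt{m(B)(1-m(A))}.
\end{equation}
\end{theorem}

\begin{corollary}
\label{criterion}
There is an absolute constant $\eps_o > 0$ such that the following are
equivalent for every compact connected group $G$.
\begin{enumerate}
\item $G$ has no small quotient.
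\item $m(A^2) > 4m(A)(1-m(A))$ for all open $A \subset G$ with $0 < m(A) < 1/2$.
\item Every product-free Borel set in $G$ has measure less than $1/4$.
\item Every product-free Borel set in $G$ has measure less than $1/4 - \eps_o$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove \eqref{BG} in $\SO(3)$, so the conjecture as stated in
\cite{JTZ} remains open. Remark \ref{so3} shows where our argument fails for
that group. Nor do we claim that \eqref{BM} is optimal in any given group
without small quotients; for very small sets in a fixed Lie group, \cite{Ma}
gives more. What Theorem \ref{main} provides is one explicit bound, valid for
all sizes and all such groups, which no other compact connected group
satisfies.
\end{remark}

\section{An outline of Theorem \ref{main}}

We deduce Theorem \ref{main} from two propositions. The first, proved in
Section \ref{proofcomp}, says that every solution of a certain differential
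inequality is a lower bound for the measure of the solutions to $xyz = e$ in
three sets. The second, proved in Section \ref{proofbar}, supplies an explicit
solution.

\subsection{Counting solutions}

For Borel functions $f_1, f_2, f_3 : G \to [0,1]$, put
\[
\Lambda(f_1,f_2,f_3) = (f_1 * f_2 * f_3)(e) \qand \alpha_i = \int_G f_i \, dm.
\]
We call $\alpha = (\alpha_1,\alpha_2,\alpha_3)$ the \textbf{mass} of the
triple. The form $\Lambda$ is non-negative and invariant under cyclic
permutations. Expanding $\Lambda(f_1,1-f_2,1-f_3) \geq 0$ and its two cyclic
analogues, we get
\begin{equation}
\label{trivial}
\Lambda(f_1,f_2,f_3) \geq V_o(\alpha) :=
\max\Big( 0, \ \max_{\{i,j,k\} = \{1,2,3\}} \alpha_i(\alpha_j + \alpha_k - 1) \Big).
\end{equation}
Stronger bounds, for which the circle is extremal, were established for
connected abelian groups by Tao \cite{Ta} and by Christ and Iliopoulou
\cite{CI}. We need a bound which is positive beyond the range
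$\alpha_1 + \alpha_2 + \alpha_3 > 1$ covered by those.

If $V$ is a function of $\alpha$, we write
$V_{ij} = \partial^2 V/\partial \alpha_i \partial \alpha_j$.

\begin{definition}[Barrier]
A $C^2$-function $V$ is \textbf{admissible} at a point if there are $i \neq j$
such that, at this point,
\begin{equation}
\label{adm}
V_{ii}, V_{jj} > 0, \quad 0 < V_{ij} < 1 \qand 5 V_{ii} V_{jj} > V_{ij}(1-V_{ij}).
\end{equation}
A \textbf{barrier} on an open set $\Omega \subset (0,1)^3$ is a function
$V \in C(\overline{\Omega}) \cap C^2(\Omega)$ which is admissible at every
point of $\Omega$ and satisfies
\[
V \leq \alpha_1 \alpha_2 \alpha_3 \ \textrm{ on } \Omega
\qand
V \leq V_o \ \textrm{ on } \partial \Omega.
\]
\end{definition}

\begin{proposition}
\label{comparison}
Suppose that $G$ has no small quotient and that $V$ is a barrier on $\Omega$.
Then $\Lambda(f_1,f_2,f_3) \geq V(\alpha)$ for every triple with mass
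$\alpha \in \Omega$.
\end{proposition}

To describe our barrier, we write $\alpha_i = \sin^2 a_i$ with
$a_i \in [0,\pi/2]$, and set
\begin{equation}
\label{defx}
x_0 = \frac{1}{2}\Big(a_1 + a_2 + a_3 - \frac{\pi}{2}\Big)
\qand
x_i = a_i - x_0, \quad \textrm{for $i = 1,2,3$}.
\end{equation}
These four numbers add up to $\pi/2$. Let $\Omega_* \subset (0,1)^3$ be the set
of all $\alpha$ for which they are positive, and define
\begin{equation}
\label{defU}
U(\alpha) = \sin^2 x_0 \, \big( 2\sqrt{\alpha_1\alpha_2\alpha_3} - \sin^2 x_0 \big).
\end{equation}

\begin{proposition}
\label{barrier}
\leavevmode
\begin{enumerate}
\item $U$ is a barrier on $\Omega_*$, and $U > 0$ on $\Omega_*$.
\item For every $p \in (0,1)^3$ with $x_0(p) = 0$, there is a barrier $V$ on
an open set containing $p$ such that $V(p) > 0$.
\end{enumerate}
\end{proposition}

\begin{remark}
\label{so3}
The inequality $\Lambda \geq U$ is false in $\SO(3)$. For the indicator
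functions of the caps $C^+_{\pi/4}$, $C^+_{\pi/4}$ and $C^-_{\pi/4}$ we have
\[
\Lambda = \int_0^{\pi/2} \frac{t}{2\pi} \cdot \frac{\sin t}{2} \, dt
= \frac{1}{4\pi} = 0.0795\ldots,
\]
while $U(\frac12,\frac12,\frac12) = \frac{4\sqrt2 - 5}{8} = 0.0821\ldots$
\end{remark}

\subsection{Proof of Theorem \ref{main}}

We first claim that
\begin{equation}
\label{positive}
\Lambda(f_1,f_2,f_3) > 0 \quad
\textrm{whenever $\alpha_1, \alpha_2, \alpha_3 > 0$ and $x_0 \geq 0$}.
\end{equation}
If $\alpha_j + \alpha_k > 1$ for some $j \neq k$, this follows from
\eqref{trivial}. Otherwise $\alpha \in (0,1)^3$ and $a_j + a_k \leq \pi/2$ for
all $j \neq k$, so that $x_i \geq a_i/2 > 0$ for $i = 1,2,3$. If $x_0 > 0$,
then $\alpha \in \Omega_*$, and we apply Proposition \ref{comparison} to $U$.
If $x_0 = 0$, we apply it to the barrier from the second part of Proposition
\ref{barrier}. This proves \eqref{positive}.

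If the angles of $A$, $B$ and $C$ add up to at least $\pi/2$, then
\eqref{positive} gives $\Lambda(1_A,1_B,1_{Cg^{-1}}) > 0$ for every $g \in G$,
and hence $g \in ABC$.

Now suppose that $m(A) + m(B) < 1$, that is, $\theta(A) + \theta(B) < \pi/2$.
The set $O = \{ 1_A * 1_B > 0 \}$ is open and contained in $AB$. The set
$C = (G \setminus O)^{-1}$ satisfies $\Lambda(1_A,1_B,1_C) = 0$ and
$\theta(C) = \pi/2 - \theta(O)$. By \eqref{positive}, either $C$ is null or
$\theta(A) + \theta(B) + \theta(C) < \pi/2$. In both cases
\[
\theta(O) > \theta(A) + \theta(B),
\]
and \eqref{BM} follows by taking sines. \qed

\subsection{Proof of Corollary \ref{criterion}}

Assume (1). Then (2) is the case $A = B$ of \eqref{BM}. Let $V$ be the barrier
which Proposition \ref{barrier} attaches to $p = (\frac14,\frac14,\frac14)$.
Choose $\eps_o \in (0,\frac14)$ so that, with $\beta = \frac14 - \eps_o$, the
point $(\beta,\beta,\beta)$ lies in the open set on which $V$ is a barrier and
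$V(\beta,\beta,\beta) > 0$. This choice does not involve $G$. If
$m(A) \geq \beta$, then Proposition \ref{comparison}, applied to $1_A$, $1_A$
and $1_{A^{-1}}$ multiplied by $\beta/m(A)$, shows that $A^2$ meets $A$. Thus
(4) holds, and (4) implies (3).

It remains to see that a small quotient violates both (2) and (3). Taking
preimages, we may assume that $G$ is $\bT$ or $\SO(3)$. In $\bT$, the arc
$(\frac38,\frac58)$ is product-free, has measure $\frac14$, and its sumset has
measure $\frac12 < \frac34$. In $\SO(3)$, let $A = C^-_{\pi/6}$, which has
measure $\frac14$. For $g, h \in A$,
\[
\angle(ghu,u) \leq \angle(ghu,-gu) + \angle(-gu,u) < \frac{2\pi}{3},
\]
so $gh \notin A$. Hence $A$ is product-free and $m(A^2) \leq \frac34$. \qed

\section{Proof of Proposition \ref{comparison}}
\label{proofcomp}

We minimize a regularized version of $\Lambda - V$ and compute a second
variation at the minimum. Bavard and Pansu \cite{BP} used second variations in
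this way to derive a differential inequality for isoperimetric profiles. The
variation that we choose is an infinitesimal and averaged form of Kemperman's
transform $(A,B) \mapsto (A \cup Ag, B \cap g^{-1}B)$ from \cite{Ke}. The
hypothesis on $G$ is only used in the next subsection.

\subsection{The directions of a gradient}

In this subsection $G$ is a Lie group, with Lie algebra $\fg$. Given a smooth
function $f$ on $G$, define $n : G \to \fg^*$ by
\begin{equation}
\label{defn}
n(x)(X) = \frac{d}{dt}\Big|_{t=0} f(xe^{tX}),
\end{equation}
and let $L \subset \fg^*$ be the linear span of the values of $n$. If $f$ is
not constant, then $L \neq 0$, and each inner product on $L$ gives rise to a
random unit vector
\[
\omega = \frac{n(x)}{|n(x)|}, \quad
\textrm{where $x$ has law } \frac{|n| \, dm}{\int_G |n| \, dm}.
\]
By right-invariance of $m$ we have $\int_G n \, dm = 0$, and thus
$\bE \omega = 0$.

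\begin{lemma}
\label{directions}
Suppose that $G$ has no small quotient and that $f$ is not constant. Then there
is an inner product on $L$ with the following property. If $\omega'$ is a
random unit vector in $L$ which is independent of $\omega$, and $K$ is any
random variable with values in $[0,1]$ and mean $q$, then
\[
\bE\big[ K \langle \omega, \omega' \rangle \big] \leq \sqrt{\frac{q(1-q)}{5}}.
\]
\end{lemma}

\begin{proof}
Set $N = \dim L$ and $Z = \langle \omega, \omega' \rangle$. For every inner
product we have $\bE Z = 0$. \\

\textbf{Case I:} $N \geq 5$. We use the isotropic position of Petty \cite{Pe}
and Lewis \cite{Le}. Start from any inner product. Since the values of $n$ span
$L$, the map $T \mapsto \int_G |Tn| \, dm$ is a norm on the endomorphisms of
$L$, so it attains a minimum on $\SL(L)$. After changing the inner product, we
may assume that the minimum is attained at the identity. Differentiating along
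$e^{tS}$, we find that $\bE \langle S\omega, \omega \rangle = 0$ for all $S$ of
trace zero. Hence $\bE \langle \omega, v \rangle^2 = 1/N$ for every unit vector
$v$, and $\bE Z^2 = 1/N$. The variance of $K$ is at most $q(1-q)$, so
\[
\bE[KZ] = \bE[(K-q)Z] \leq \sqrt{q(1-q)/N}.
\]

\textbf{Case II:} $N \leq 4$. Let $H$ be the identity component of the closed
subgroup
\[
\{ h \in G \, : \, f(xh) = f(x) \textrm{ for all } x \in G \}.
\]
Its Lie algebra $\fh$ is the annihilator of $L$, so $H$ has codimension $N$ and
$L = (\fg/\fh)^*$. Choose an $H$-invariant inner product on $L$. By Proposition
\ref{codim} in the appendix, $N = 4$ and $H$ is transitive on the unit sphere
of $L$. Since $n(xh) = n(x) \circ \Ad_h$ for $h \in H$, the law of $\omega$ is
$H$-invariant, and therefore uniform. It follows that $Z$ is distributed as
$\sin t$, where $t$ has density $\frac{2}{\pi}\cos^2 t$ on $[-\pi/2,\pi/2]$.

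Replacing $(K,Z)$ with $(1-K,-Z)$ if needed, we may assume that $q \leq 1/2$.
Choose $\tau \in [0,\pi/2]$ so that the event $Z \geq \sin \tau$ has
probability $q$. Among all $K$ with mean $q$, the indicator of this event
maximizes $\bE[KZ]$, and the maximum equals
\[
M = \frac{2}{3\pi} \cos^3 \tau.
\]
Note that $M \leq q$. If $\cos^2 \tau \leq 1/2$, then $M \leq 1/10$, and so
$5M^2 \leq q/2 \leq q(1-q)$. If $\cos^2 \tau \geq 1/2$, we use
$0 \leq 1 - 2q = \frac{4}{\pi} \int_0^\tau \cos^2 t \, dt
\leq \frac{4}{\pi} \sin \tau$ and $16/\pi^2 < 7/4$ to get
\[
4q(1-q) \geq 1 - \tfrac{7}{4} \sin^2 \tau
\geq 1 - (1 + \cos^2 \tau + \cos^4 \tau)\sin^2 \tau
= \cos^6 \tau \geq 20 M^2,
\]
where the last step holds because $9\pi^2 > 80$.
\end{proof}

\subsection{Reduction to Lie groups}

By the Peter--Weyl theorem, there are closed normal subgroups $H$ of $G$, with
$G/H$ a Lie group, for which the averages of $f_1, f_2, f_3$ over the cosets of
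$H$ are arbitrarily close to $f_1, f_2, f_3$ in $L^2(G)$. The averages take
values in $[0,1]$ and have the same mass, the group $G/H$ has no small
quotient, and $\Lambda$ is continuous on $L^2(G)^3$. We may therefore assume
from now on that $G$ is a Lie group.

\subsection{A smooth minimizer}

Suppose, for a contradiction, that some triple with mass $\alpha \in \Omega$
satisfies $\Lambda(f_1,f_2,f_3) < V(\alpha)$. For a smooth
conjugation-invariant probability density $k$ on $G$, put
\[
\Lambda_k(f_1,f_2,f_3) = \Lambda(f_1,f_2,f_3 * k)
= \iiint f_1(x) f_2(y) f_3(z) \, k\big((xyz)^{-1}\big) \, dx \, dy \, dz.
\]
This form is again cyclically invariant and satisfies \eqref{trivial}. Let
\[
\chi(t) = t \log t + (1-t) \log(1-t) + \log 2,
\]
which is continuous, strictly convex and non-negative on $[0,1]$, and define
\[
J(f_1,f_2,f_3) = \Lambda_k(f_1,f_2,f_3)
+ \eps \sum_{i=1}^3 \int_G \chi(f_i) \, dm - V(\alpha).
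\]
If $k$ is concentrated close enough to $e$ and $\eps > 0$ is small enough, then
$J$ takes a negative value. We fix such $k$ and $\eps$.

The triples of $[0,1]$-valued functions with mass in $\overline{\Omega}$ form a
weakly compact subset of $L^2(G)^3$. On this set the mass is weakly continuous.
So is $\Lambda_k$, since its kernel is a uniform limit of finite sums of
products of functions of one variable. The middle term of $J$ is convex and
norm-continuous, hence weakly lower semicontinuous. Thus $J$ attains a
\emph{negative} minimum on this set. From now on $(f_1,f_2,f_3)$ denotes a
minimizer and $\alpha$ its mass.

If $\alpha \in \partial \Omega$, then $J \geq V_o(\alpha) - V(\alpha) \geq 0$.
Hence $\alpha \in \Omega$. After a cyclic relabelling, we may assume that
\eqref{adm} holds at $\alpha$ with $\{i,j\} = \{1,2\}$. Define the smooth
functions
\begin{gather*}
K(z) = (f_3 * k)(z^{-1}) \in [0,1], \\
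\phi_1(x) = \int_G K(xy) f_2(y) \, dy
\qand
\phi_2(y) = \int_G f_1(x) K(xy) \, dx,
\end{gather*}
so that $\Lambda_k(f_1,f_2,f_3) = \int f_1 \phi_1 \, dm = \int f_2 \phi_2 \, dm$.

Let $i \in \{1,2\}$. Then $f_i$ minimizes
$\int (\phi_i f + \eps \chi(f)) \, dm$ among $[0,1]$-valued functions $f$ with
integral $\alpha_i$. As $0 < \alpha_i < 1$, there is $t_i \in \bR$ such that
the function $(1 + e^{(\phi_i - t_i)/\eps})^{-1}$ has integral $\alpha_i$. At
every point, the value of this function is the unique minimizer of
$s \mapsto (\phi_i - t_i)s + \eps \chi(s)$ on $[0,1]$. It must therefore agree
with $f_i$ almost everywhere. \\

\emph{To summarize:} We may assume that $f_1$ and $f_2$ are smooth, take values
in a compact subset of $(0,1)$, and satisfy
\begin{equation}
\label{EL}
\eps \chi'(f_i) + \phi_i = t_i, \quad \textrm{for $i = 1,2$}.
\end{equation}

\subsection{Differentiating along translations}

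Define $n_1, n_2 : G \to \fg^*$ by
\[
n_1(x)(X) = \frac{d}{dt}\Big|_{t=0} f_1(xe^{tX})
\qand
n_2(y)(X) = \frac{d}{dt}\Big|_{t=0} f_2(e^{tX}y).
\]
By invariance of $m$,
\[
\phi_1(xe^{tX}) = \int_G K(xy) f_2(e^{-tX}y) \, dy
\qand
\phi_2(e^{tX}y) = \int_G f_1(xe^{-tX}) K(xy) \, dx.
\]
Differentiating \eqref{EL}, we thus obtain
\begin{equation}
\label{jacobi}
\begin{aligned}
\eps \chi''(f_1(x)) \, n_1(x) &= \int_G K(xy) \, n_2(y) \, dy, \\
\eps \chi''(f_2(y)) \, n_2(y) &= \int_G K(xy) \, n_1(x) \, dx.
\end{aligned}
\end{equation}
Since $\chi'' > 0$, the values of $n_1$ and the values of $n_2$ span the same
subspace $L \subset \fg^*$.

If $L = 0$, then $f_1$ and $f_2$ are constant, because $G$ is connected, and
$J \geq \alpha_1\alpha_2\alpha_3 - V(\alpha) \geq 0$. This is impossible. Hence
$f_1$ is not constant, and we equip $L$ with the inner product given by Lemma
\ref{directions} for $f = f_1$. Put
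\[
P_i = \int_G |n_i| \, dm > 0
\qand
D = \iint K(xy) \langle n_1(x), n_2(y) \rangle \, dx \, dy.
\]
Pairing the identities \eqref{jacobi} with $n_1$ and $n_2$ respectively, and
integrating, gives
\begin{equation}
\label{energy}
\eps \int_G \chi''(f_1) |n_1|^2 \, dm = D = \eps \int_G \chi''(f_2) |n_2|^2 \, dm.
\end{equation}
We now regard $x$ and $y$ as independent random elements with laws
$|n_1| \, dm/P_1$ and $|n_2| \, dm/P_2$, and we write
\[
K = K(xy), \quad q = \bE K \qand
Z = \Big\langle \frac{n_1(x)}{|n_1(x)|}, \frac{n_2(y)}{|n_2(y)|} \Big\rangle.
\]
In this notation, $D/(P_1P_2) = \bE[KZ]$.

\subsection{The second variation}

Fix $w_1, w_2 \in \bR$. For small $|t|$, the triple
\[
\Big( f_1 + t w_1 \frac{|n_1|}{P_1}, \ f_2 + t w_2 \frac{|n_2|}{P_2}, \ f_3 \Big)
\]
takes values in $[0,1]$ and has mass $\alpha + t(w_1,w_2,0) \in \Omega$. Along
this path, $J$ is a $C^2$-function of $t$ with a minimum at $t = 0$. By
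\eqref{energy}, the non-negativity of its second derivative reads
\[
\Big( \frac{D}{P_1^2} - V_{11} \Big) w_1^2 + 2(q - V_{12}) w_1 w_2
+ \Big( \frac{D}{P_2^2} - V_{22} \Big) w_2^2 \geq 0,
\]
where the derivatives of $V$ are evaluated at $\alpha$. Since $w_1$ and $w_2$
are arbitrary, this quadratic form is positive semidefinite. Together with the
Cauchy--Schwarz inequality in $\bR^2$, this gives
\begin{align}
\sqrt{V_{11}V_{22}} + |q - V_{12}|
&\leq \sqrt{V_{11}V_{22}}
+ \sqrt{\Big( \frac{D}{P_1^2} - V_{11} \Big)\Big( \frac{D}{P_2^2} - V_{22} \Big)}
\nonumber \\
&\leq \frac{D}{P_1P_2} = \bE[KZ]. \label{second}
\end{align}
Recall that $0 < V_{12} < 1$, and define
\[
K' = \frac{V_{12}}{q} K \ \textrm{ if } V_{12} \leq q,
\qquad
K' = 1 - \frac{1-V_{12}}{1-q}(1-K) \ \textrm{ if } V_{12} > q.
\]
Then $K'$ takes values in $[0,1]$, has mean $V_{12}$, and
$\bE|K - K'| = |q - V_{12}|$. As $|Z| \leq 1$, we conclude from \eqref{second}
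and Lemma \ref{directions} that
\[
\sqrt{V_{11}V_{22}} \leq \bE[K'Z] \leq \sqrt{\frac{V_{12}(1-V_{12})}{5}}.
\]
This contradicts \eqref{adm}, and Proposition \ref{comparison} is proved. \qed

\section{Proof of Proposition \ref{barrier}}
\label{proofbar}

We keep the notation \eqref{defx}, and abbreviate
\[
s_i = \sin a_i, \quad c_i = \cos a_i \qand
\sigma_i = \sin 2a_i = \frac{d\alpha_i}{da_i}.
\]

\subsection{A symmetric formula for $U$}

Let
\[
F = s_1s_2s_3 + s_1c_2c_3 + c_1s_2c_3 + c_1c_2s_3 \qand E = \frac{F-1}{2}.
\]
By the addition formula for the sine,
$F = 2s_1s_2s_3 + \sin(a_1+a_2+a_3) = 2s_1s_2s_3 + \cos 2x_0$. Hence
\begin{equation}
\label{UE}
E = s_1s_2s_3 - \sin^2 x_0 \qand U = \alpha_1\alpha_2\alpha_3 - E^2.
\end{equation}
In particular, $U \leq \alpha_1\alpha_2\alpha_3$. Also, $U$ is continuous on
$[0,1]^3$ and smooth on $(0,1)^3$.

At each point of $\partial \Omega_*$, one of $x_0, \ldots, x_3$ vanishes. If
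$x_0 = 0$, then $E = s_1s_2s_3$ and $U = 0$. Replacing $(a_2,a_3)$ with
$(\pi/2 - a_2, \pi/2 - a_3)$ preserves $F$ and exchanges $x_0$ with $x_1$. So
if $x_1 = 0$, then $E = s_1c_2c_3$ and
\[
U = \alpha_1\alpha_2\alpha_3 - \alpha_1(1-\alpha_2)(1-\alpha_3)
= \alpha_1(\alpha_2 + \alpha_3 - 1).
\]
The two remaining faces are symmetric to this one. Thus $U \leq V_o$ on
$\partial \Omega_*$.

For $\{i,j,k\} = \{1,2,3\}$, put $u_k = \cos(a_i - a_j)$ and
$v_k = \sin(a_i + a_j)$, so that
\[
F = u_k s_k + v_k c_k.
\]
From \eqref{defx} we read off
\[
v_k = \cos(x_0 - x_k), \quad c_k = \cos(x_0 + x_k), \quad
u_k = \cos(x_i - x_j), \quad s_k = \cos(x_i + x_j).
\]
Consequently,
\begin{equation}
\label{diffs}
v_k - c_k = 2 \sin x_0 \sin x_k \qand u_k - s_k = 2 \sin x_i \sin x_j.
\end{equation}
Both differences are non-negative on $\overline{\Omega_*}$, and their product
\[
\kappa = (u_k - s_k)(v_k - c_k)
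\]
does not depend on $k$. Furthermore,
\begin{equation}
\label{Epos}
2E = s_k(u_k - s_k) + c_k(v_k - c_k) \geq 0 \quad \textrm{on $\overline{\Omega_*}$}.
\end{equation}
By \eqref{UE}, it follows that $U = (s_1s_2s_3 + E)\sin^2 x_0 > 0$ on
$\Omega_*$.

\subsection{The second derivatives of $U$}

\begin{lemma}
\label{hessian}
On $(0,1)^3$ we have, for $i = 1,2,3$,
\[
\sigma_i^2 \, U_{ii} = E + \frac{\kappa}{\sigma_i},
\qand
U_{12} = \frac12 + \frac{v_3(v_3 - c_3) - u_3(u_3 - s_3)}{2\sigma_1\sigma_2}.
\]
\end{lemma}

\begin{proof}
We differentiate $4U = 4\alpha_1\alpha_2\alpha_3 - F^2 + 2F - 1$. For the first
formula, drop the index $i$ and write $F = us + vc$, where $u$ and $v$ do not
depend on $\alpha_i$. The functions $s^2$ and $c^2$ are affine in $\alpha_i$,
while the second derivatives of $s$, $c$ and $sc$ are $-1/(4s^3)$, $-1/(4c^3)$
and $-1/(4s^3c^3)$. Therefore
\[
\sigma^2 U_{ii} = \frac{uv - uc^3 - vs^3}{2sc}.
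\]
Since $uc^3 + vs^3 = uc + vs - scF$, the numerator equals
$(u-s)(v-c) + sc(F-1) = \kappa + \sigma E$, as required.

For the second formula, we expand
\begin{multline*}
F^2 = \alpha_1\alpha_2\alpha_3 + \alpha_1(1-\alpha_2)(1-\alpha_3)
+ (1-\alpha_1)\alpha_2(1-\alpha_3) \\
+ (1-\alpha_1)(1-\alpha_2)\alpha_3
+ \tfrac12(\sigma_1\sigma_2 + \sigma_2\sigma_3 + \sigma_3\sigma_1).
\end{multline*}
Using $d\sigma_i/d\alpha_i = 2\cos(2a_i)/\sigma_i$ and
$\cos 2a_1 \cos 2a_2 = u_3^2 - v_3^2$, we get
\[
(F^2)_{12} = 4\alpha_3 - 2 + \frac{2(u_3^2 - v_3^2)}{\sigma_1\sigma_2}.
\]
From $F = u_3s_3 + v_3c_3$ we also get
$F_{12} = (u_3s_3 - v_3c_3)/(\sigma_1\sigma_2)$. It remains to insert these
expressions into $4U_{12} = 4\alpha_3 - (F^2)_{12} + 2F_{12}$.
\end{proof}

\begin{lemma}
\label{inequality}
Let $\alpha \in \overline{\Omega_*} \cap (0,1)^3$, and label the coordinates so
that $\sigma_1, \sigma_2 \leq \sigma_3$. Then, at $\alpha$,
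\begin{equation}
\label{weak}
U_{11}, U_{22} > 0, \quad \frac16 \leq U_{12} \leq \frac56 \qand
5U_{11}U_{22} \geq U_{12}(1 - U_{12}).
\end{equation}
The last inequality is strict unless $\alpha \in \partial \Omega_*$ and
$\sigma_1 = \sigma_2 = \sigma_3$.
\end{lemma}

\begin{proof}
Write $s, c, u, v$ for $s_3, c_3, u_3, v_3$. By \eqref{diffs}, there are
$\lambda, \mu \geq 0$ with
\[
v = (1+\lambda)c \qand u = (1+\mu)s,
\]
and both are positive if $\alpha \in \Omega_*$. Set $X = \lambda c^2$,
$Y = \mu s^2$ and $P = \sigma_1\sigma_2 > 0$. By \eqref{Epos} and the
definition of $\kappa$,
\[
2E = X + Y \qand \kappa sc = XY.
\]
We shall use the identities $2uv = \sigma_1 + \sigma_2$ and
$u^2 + v^2 - 1 = \sigma_1\sigma_2$. The first gives $uv \leq \sigma_3 = 2sc$,
that is,
\begin{equation}
\label{lambdamu}
\lambda + \mu + \lambda\mu \leq 1.
\end{equation}
The second gives
\[
P = (2+\lambda)X + (2+\mu)Y \leq 3(X+Y).
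\]
In particular $E > 0$, so $U_{11}, U_{22} > 0$ by Lemma \ref{hessian}. Since
$1/\sigma_1 + 1/\sigma_2 = 2uv/P \geq 2sc/(3(X+Y))$, the same lemma yields
\begin{equation}
\label{lower}
4P^2 U_{11}U_{22}
= \Big( X + Y + \frac{2\kappa}{\sigma_1} \Big)\Big( X + Y + \frac{2\kappa}{\sigma_2} \Big)
\geq (X+Y)^2 + \frac43 XY.
\end{equation}
Next, $v(v-c) = (1+\lambda)X$ and $u(u-s) = (1+\mu)Y$, so the formula for
$U_{12}$ becomes
\[
2P U_{12} = (3+2\lambda)X + Y \qand 2P(1 - U_{12}) = X + (3+2\mu)Y.
\]
Each of these two numbers is at most five times the other, which shows that
$\frac16 \leq U_{12} \leq \frac56$. In their product, the coefficient of $XY$
is $10 + 6(\lambda + \mu) + 4\lambda\mu$, which is at most $16$ by
\eqref{lambdamu}. Combining this with \eqref{lower}, we arrive at
\[
4P^2 \big( 5U_{11}U_{22} - U_{12}(1-U_{12}) \big)
\geq 2(1-\lambda)X^2 + 2(1-\mu)Y^2 + \frac23 XY \geq 0.
\]
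As $X + Y > 0$, the middle expression can only vanish if $(\lambda,\mu)$ is
$(1,0)$ or $(0,1)$. In that case $\alpha \in \partial \Omega_*$ and
$\sigma_1 + \sigma_2 = 2uv = 2\sigma_3$, which forces
$\sigma_1 = \sigma_2 = \sigma_3$.
\end{proof}

Since $U$ is symmetric in its three variables, Lemma \ref{inequality} shows
that it is admissible throughout $\Omega_*$. This completes the proof of the
first part of Proposition \ref{barrier}.

\subsection{Moving the boundary}

Fix $p \in (0,1)^3$ with $x_0(p) = 0$. At $p$ we have $x_i = a_i > 0$ for
$i = 1,2,3$, and $U = 0$. Choose an open ball $Q$ around $p$, with closure in
$(0,1)^3$, such that
\[
x_1, x_2, x_3 > 0 \qand U < \tfrac12 \alpha_1\alpha_2\alpha_3
\quad \textrm{on $\overline{Q}$}.
\]
Then $\Omega_* \cap Q = \{ x_0 > 0 \} \cap Q$. Where $x_0 = 0$, the numbers
$2a_1, 2a_2, 2a_3$ are the angles of a Euclidean triangle, and their sines are
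equal only if this triangle is equilateral. By Lemma \ref{inequality}, $U$ is
therefore admissible at all points of $\overline{\Omega_*} \cap Q$ other than
$p_o = (\frac14,\frac14,\frac14)$. We shall use twice that admissibility is an
open condition on the Hessian.

\subsubsection{Making the barrier admissible at $p$}

We claim that there is a smooth function $w$ with $1 \leq w \leq 2$, equal to
$1$ outside $Q$, such that $wU$ is a barrier on $\Omega_*$ and is admissible at
$p$. If $p \neq p_o$, take $w = 1$.

If $p = p_o$, take $w = 1 + t\varphi$ with $0 < t < 1/5$. Here $\varphi$ is a
smooth $[0,1]$-valued function with compact support in $Q$, equal to $1$ on a
smaller open ball $Q'$ around $p$. On $\overline{\Omega_*} \cap Q'$, the
function $wU = (1+t)U$ is admissible by \eqref{weak}, because
$(1+t)U_{12} < 1$ and
\[
5(1+t)^2 U_{11}U_{22} \geq (1+t)^2 U_{12}(1-U_{12})
> (1+t)U_{12}\big(1 - (1+t)U_{12}\big).
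\]
On the compact set $(\overline{\Omega_*} \cap \supp \varphi) \setminus Q'$, the
function $U$ is admissible, and hence so is $wU$ when $t$ is small. Finally,
$wU < \alpha_1\alpha_2\alpha_3$ on $\overline{Q}$, and $wU = U$ on
$\partial \Omega_*$ since $U$ vanishes on $\partial \Omega_* \cap Q$. This
proves the claim.

\subsubsection{Finishing the proof of Proposition \ref{barrier}}

Choose an open ball $Q'' \subset Q$ around $p$ such that $wU$ is admissible on
its closure, and a smooth function $\psi \geq 0$ with compact support in $Q''$
and $\psi(p) > 0$. For $\delta > 0$, set $z = x_0 + \delta\psi$ and
\[
V = w \sin^2 z \, \big( 2\sqrt{\alpha_1\alpha_2\alpha_3} - \sin^2 z \big),
\qquad
\Omega = \Omega_* \cup \big( Q'' \cap \{ z > 0 \} \big).
\]
Outside $\supp \psi$, the function $V$ and the set $\Omega$ coincide with $wU$
and $\Omega_*$. As $\delta \to 0$, we have $V \to wU$ in
$C^2(\overline{Q''})$. So for small $\delta$, the function $V$ is admissible
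and smaller than $\alpha_1\alpha_2\alpha_3$ on $Q''$. Moreover
$\Omega \cap Q'' = \{ z > 0 \} \cap Q''$, and thus $V = 0 \leq V_o$ on
$\partial \Omega \cap Q''$. Hence $V$ is a barrier on $\Omega$. Since
$z(p) = \delta\psi(p)$ is positive and small, we have $p \in \Omega$ and
$V(p) > 0$. \qed

\appendix

\section{Subgroups of small codimension}

The following standard fact was used in Lemma \ref{directions}. We include a
short proof.

\begin{proposition}
\label{codim}
Let $G$ be a compact connected Lie group with no small quotient, and let $H$ be
a closed connected subgroup of codimension $N$, where $1 \leq N \leq 4$. Then
$N = 4$, and $H$ acts transitively on the unit sphere of $(\fg/\fh)^*$ for
every $H$-invariant inner product.
\end{proposition}

\begin{proof}
Since $G$ does not map onto $\bT$, the Lie algebra $\fg$ is semisimple. It has
no ideal isomorphic to $\mathfrak{su}(2)$, as the adjoint action on such an
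ideal would map $G$ onto $\SO(3)$. Every other compact simple Lie algebra has
dimension at least $8$, so every proper ideal of $\fg$ has codimension at least
$8$.

Let $\fm$ be the orthogonal complement of $\fh$ for an $\Ad$-invariant inner
product on $\fg$, and let $\fk$ be the kernel of the action of $\fh$ on
$\fm \cong \fg/\fh$. Then $\fk$ is an ideal in $\fh$ which commutes with
$\fm$, so it is a proper ideal in $\fg$. The image $\mathfrak{a} \cong \fh/\fk$
of $\fh$ in $\mathfrak{so}(N)$ thus has dimension at least $8 - N$. This rules
out $N \leq 3$.

For $N = 4$, the algebra $\mathfrak{a}$ has dimension at least $4$ and lies in
$\mathfrak{so}(4) = \mathfrak{su}(2) \oplus \mathfrak{su}(2)$. Proper
subalgebras of $\mathfrak{su}(2)$ have dimension at most $1$, so
$\mathfrak{a}$ projects onto one of the two summands. Its intersection with
that summand is an ideal of the summand, and is non-zero by counting
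dimensions. Hence $\mathfrak{a}$ contains the whole summand. The corresponding
subgroup of $\SO(4)$ consists of the left or the right multiplications by unit
quaternions, and is transitive on the sphere.
\end{proof}

\end{document}
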